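\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newcommand{\kk}{\Bbbk}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\catR}{\mathbf R}
\newcommand{\catA}{\mathbf A}
\newcommand{\cB}{\mathbf{cB}}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\tilde e}
\newcommand{\Cup}{{\cup}}
\renewcommand{\Cup}{{\cup}}
\newcommand{\cu}{{\cup}}
\newcommand{\ca}{{\cap}}
\newcommand{\arr}[1]{\xrightarrow{\,#1\,}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\wt}{wt}

\newtheorem{alphatheorem}{Theorem}
\renewcommand{\thealphatheorem}{\Alph{alphatheorem}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{eg}[theo]{Example}
\numberwithin{equation}{section}

\begin{document}
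\title{Crystals and branching rules for Brauer categorifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the socle of $B_iL$ for an irreducible object $L$ of any Brauer
or nilpotent iquantum categorification over an algebraically closed field of
characteristic other than 2. It is multiplicity-free and isomorphic to the
head. It is irreducible except at the nodes $\pm\frac12$, where each string
of the branching graph can fork once. We then show how to read the branching
graph off from an ordinary Kac--Moody crystal. As applications, we obtain
modular branching rules in types B, C and D: for the tensor product of the
natural module with any irreducible module of a symplectic, orthogonal or
spin group, and for the restriction of irreducible modules of Brauer and
cyclotomic Brauer algebras.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

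Kleshchev's modular branching rule \cite{K1} describes the socle of the
restriction of an irreducible representation of a symmetric group. Its
companion for the general linear group, due to Brundan and Kleshchev
\cite{BK}, describes the socle of the tensor product of an irreducible module
with the natural module. In both cases the answer is a crystal graph.
Following work of Grojnowski and Vazirani \cite{GV}, Chuang and Rouquier
\cite[Prop.~5.20]{CR} found the general reason. In any
$\mathfrak{sl}_2$-categorification, a Chevalley functor takes an irreducible
object to zero or to an object with irreducible socle and head. Much of the
usefulness of categorical actions in type A comes from this theorem.

In types B, C and D, the natural structure is an action of the affine Brauer
category of Rui and Song \cite{RS}. Brundan, Savage and Webster \cite{BSW}
proved recently that these {\em Brauer categorifications} are equivalent to
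even nilpotent 2-representations of one of the 2-iquantum groups of
\cite{BWW}; see also \cite{GRS2,GRSW}. So the generating endofunctor
decomposes as $B=\bigoplus_{i\in I}B_i$, where $I$ is the ground field $\kk$,
and the $B_i$ categorify the generators of an iquantum group. Let
$h:=\frac12$. For $i\notin\{0,\pm h\}$, the functors $B_i$ and $B_{-i}$ define
an $\mathfrak{sl}_2$-categorification. This is not so at the three remaining
nodes, which are what distinguishes types B, C and D from type A, and the
theorem of Chuang and Rouquier says nothing about them.

\medskip

In this article, we prove the missing theorem and deduce the branching rules.
The {\em branching graph} of a categorification has the irreducible objects as
its vertices, with an arrow $L\arr iK$ when $K$ is a subobject of $B_iL$.

\begin{alphatheorem}\label{thma}
Let $K$ and $L$ be irreducible objects of an Abelian or Karoubian nilpotent
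iquantum categorification, for example, a Brauer categorification.
\begin{enumerate}
\item[(i)] For every $i\in I$, we have
$\dim\Hom(K,B_iL)=\dim\Hom(B_iL,K)\leq1$.
In particular, $L\arr iK$ if and only if $K\arr{-i}L$.
\item[(ii)] If $i\neq\pm h$ and $B_iL\neq0$ then $B_iL$ has irreducible socle.
\item[(iii)] The socle of $B_{\pm h}L$ has length at most two. Each connected
component of the graph formed by the arrows labelled $h$ is either a finite
directed path or a {\em fork}
$$
\bullet\to\cdots\to\bullet\;
\begin{array}{l}\nearrow\\[-1mm]\searrow\end{array}
\begin{array}{l}\bullet\to\cdots\to\bullet\\[3mm]\bullet\to\cdots\to\bullet\end{array}
$$
with two branches of the same length, possibly with all arrows reversed.
\end{enumerate}
Moreover, the socle of $BL$ is multiplicity-free.
\end{alphatheorem}

Forks do occur (Example~\ref{forkeg}), so the literal analog of the type A
theorem is false. The position of a fork is pinned down in
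Section~\ref{forks}. Theorem~\ref{thma} applies, for instance, to category
$\mathcal O$ and to Harish-Chandra modules for $\mathfrak{so}_N$ and
$\mathfrak{sp}_N$.

Next, we compute the branching graph. Theorem~\ref{comparison} does this
whenever the functors $B_i$ have a ``leading term'' whose branching graph is
known. The new graph is obtained from the old one by deleting some arrows,
according to an explicit inequality, and then doubling those which remain.

Here is the result for algebraic groups. Let $G$ be $\operatorname{Sp}_N(\kk)$
or $\operatorname{Spin}_N(\kk)$, with $N\geq3$ in the second case, and let $V$
be its natural module. Set $\eta:=-1$ in the symplectic case, $\eta:=1$
otherwise, and $n:=\lfloor N/2\rfloor$. For a dominant weight
$\mu=(\mu_1,\dots,\mu_n)$, let
$$
c_r:=\eta\big(\mu_r-r+\tfrac{N-\eta}2\big)\in\kk\qquad(1\leq r\leq n).
$$
Given $i\in\kk$, go through the rows $r=1,\dots,n$, recording $+$ if
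$c_r+\eta=i$ and $-$ if $c_r=i$. Delete adjacent pairs ${-}{+}$ until none
remain. This leaves $\eps_i(\mu)$ signs $+$ followed by $\varphi_i(\mu)$ signs
$-$. If $\eps_i(\mu)>0$, let $\te_i\mu$ be obtained by adding $1$ in the row of
the last remaining $+$. So far, this is the signature rule for
$\operatorname{GL}_n$. We say that $\mu$ is {\em $i$-admissible} if
$\eps_i(\mu)>0$ and
$$
\begin{cases}
\varphi_{-i}(\mu)\leq\varphi_i(\mu)+\delta_{i,(-1)^Nh}&\text{if }i\neq0,\\
\varphi_0(\mu)\equiv N\pmod2&\text{if }i=0.
\end{cases}
$$

\begin{alphatheorem}\label{thmb}
For every dominant weight $\mu$, the socle and the head of $V\otimes L(\mu)$
are isomorphic and multiplicity-free. They contain $L(\nu)$ if and only if one
of the following holds:
\begin{enumerate}
\item[(i)] $\nu=\te_i\mu$ for some $i$ such that $\mu$ is $i$-admissible;
\item[(ii)] $\mu=\te_i\nu$ for some $i$ such that $\nu$ is $i$-admissible;
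\item[(iii)] $N$ is odd, $\nu=\mu$ and $\varphi_0(\mu)=0$.
\end{enumerate}
\end{alphatheorem}

There is no restriction on the weight, the rank or the odd characteristic.

Now consider the Brauer algebra of rank $m$ with any parameter $\delta\in\kk$.
Its irreducible modules are the non-zero modules $D_m(b)$, where $b$ is a
$p$-regular partition with $m-|b|\in2\Z_{\geq 0}$, and $p$ is the
characteristic. When $|b|=m$, these are modules for the symmetric group, and
Kleshchev's rule applies. Give the node in row $r$ and column $c$ the residue
$\frac{\delta-1}2+c-r$. Let $\te_ib$ be the partition obtained by removing the
good $i$-node, if there is one, and let $\varphi_i(b)$ be the number of
conormal $i$-nodes. Join $b$ and $\te_ib$ by an edge if $i\neq0$ and
$\varphi_{-i}(b)\leq\varphi_i(b)+\delta_{i,h}$, or if $i=0$ and $\varphi_0(b)$
is even.

\begin{alphatheorem}\label{thmc}
If $|b|<m$, the socle of the restriction of $D_m(b)$ to the Brauer algebra of
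rank $m-1$ is $\bigoplus_{b'}D_{m-1}(b')$, summing over the neighbors $b'$ of
$b$ in this graph.
\end{alphatheorem}

This is the level one case of Theorem~\ref{cyc}, which treats cyclotomic Brauer
algebras of all levels.

\medskip

The combinatorics which emerges was anticipated, without categories, by
Watanabe \cite{W}. His {\em icrystals} have functions $\beta_i$, and Kashiwara
operators which sometimes produce a combination of two basis vectors. Our
formula for $\beta_i$ in Theorem~\ref{comparison} has the form of his formula
for the icrystal attached to an ordinary crystal. We make no use of his
results. Over the complex numbers, restrictions of irreducible modules of
Brauer algebras were described by De Visscher and Martin \cite{DM}. We do not
know of earlier versions of Theorems~\ref{thmb} and \ref{thmc} in positive
characteristic. The other main theorem of \cite{CR}, on derived equivalences,
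is not addressed here.

The proof in \cite{CR} rests on the classification of minimal
categorifications. We argue directly instead. Consider the relation which says
that a power of the dot kills $B_iL$, and push it through two crossings. In
most cases the resulting identity (Lemma~\ref{key}) forces the image of the
highest non-zero power of the dot to lie in every non-zero subobject of
$B_{-i}L$. The underlying calculation is a variant of one in
\cite[Sec.~7]{BSW}. The cases left over are handled using the iSerre relation
and the positivity of composition multiplicities.

\medskip\noindent{\em Preliminaries.}
The field $\kk$ is algebraically closed of characteristic $p\neq2$. We follow
the conventions of \cite{BSW}. So $I=\kk$,
$a_{i,j}=2\delta_{i,j}-\delta_{i,j+1}-\delta_{i,j-1}$, and
$\varsigma_i=\delta_{i,h}-\delta_{i,0}$. Note that $a_{i,-i}$ is $2$ for $i=0$,
is $-1$ for $i=\pm h$, and is $0$ otherwise. An iweight $\lambda$ has
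coordinates $\lambda_i=-\lambda_{-i}\in\Z$ and a type $t(\lambda)\in\{0,1\}$.
The functor $B_i$ changes iweights by $-\alpha_i$, and it is left and right
adjoint to $B_{-i}$. For a Laurent series $g(u)$ in $u^{-1}$, we write
$[g(u)]_{u:-1}$ for its $u^{-1}$-coefficient and $[g(u)]_{u:<0}$ for its part
of negative degree.

\section{Rank one relations}\label{relations}

Until the end of Section~\ref{compare}, we assume that
\begin{center}
\fbox{$\catR$ is a nilpotent Abelian or Karoubian iquantum categorification.}
\end{center}
By \cite[Th.~B]{BSW}, this includes all Brauer categorifications. Let $\catA$
be $\catR$ in the Abelian case. In the Karoubian case, let $\catA$ be the
category of locally finite-dimensional $\catR$-modules. The word
``irreducible'' refers to $\catA$.

Irreducible objects have endomorphism algebra $\kk$, composition
multiplicities are finite, and every non-zero object has a composition factor.
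For irreducible $L$, every non-zero quotient of $B_iL$ has an irreducible
quotient, and every non-zero subobject of $B_iL$ has an irreducible subobject.
In the Karoubian case, this holds because $B_iL$ and its pointwise dual are
finitely generated. The matrix $([B_iL:K])_{K,L}$ has finitely supported
columns in the Abelian case. It has finitely supported rows in the Karoubian
case, as $[B_iL:K]=\dim\Hom(B_{-i}P_K,L)$ for the projective cover $P_K$ of
$K$. In both cases, composition of functors corresponds to multiplication of
these matrices.

We write the relations of \cite[Def.~3.5]{BWW} algebraically, with the
parameters of \cite[Sec.~3]{BSW}. On $B_kB_l$, let $x$ and $y$ be the dots on
the left and right factors, and let $s\colon B_kB_l\to B_lB_k$ be the crossing.
The cups and caps $\cu\colon\mathrm{id}\to B_kB_{-k}$ and
$\ca\colon B_kB_{-k}\to\mathrm{id}$ satisfy the zig-zag identities. Fix
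$i\in I$, and set
$$
j:=-i,\qquad a:=a_{i,j}.
$$
We have
\begin{gather}
(x+y)\cu=0,\qquad\ca(x+y)=0,\qquad s^2=0\ \text{ on }B_kB_k,\label{r1}\\
sx-ys=\delta_{k,l}-\delta_{k,-l}\,\cu\ca=xs-sy\ \text{ on }B_kB_l.\label{r2}
\end{gather}
On the iweight subcategory $\catA_\lambda$, the bubble generating function
$O_i(u)$ satisfies
\begin{equation}\label{r3}
\zeta_i(\lambda)O_i(u)=P_i(u)+\ca(u-y)^{-1}\cu,
\end{equation}
where the cup has target $B_jB_i$. Here $\zeta_i(\lambda)\in\kk^\times$, and
$P_i(u)$ is the fake bubble polynomial if $i\neq0$. Also $P_0(u)=-\frac1{2u}$
and $\zeta_0(\lambda)=\frac12(-1)^{t(\lambda)+1}$. For $i\neq0$, the curl and
quadratic relations, with target $B_iB_j$, are
\begin{equation}\label{r4}
s\cu=P_i(x)\cu,\qquad
s^2=-t_{i,j}(x-y)^{-a}+\big[P_i(u)(u-x)^{-1}\cu\ca(u-x)^{-1}\big]_{u:-1},
\end{equation}
where $t_{i,j}\in\kk^\times$. The precise constants matter only once, and only
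at the nodes $\pm h$:
\begin{equation}\label{constants}
t_{h,-h}=1,\qquad t_{-h,h}=-1,\qquad\zeta_h(\lambda)=1,\qquad
\zeta_{-h}(\lambda)=2(-1)^{\lambda_h+1}.
\end{equation}
The mirror images of these relations also hold, so all of our arguments may
be applied to $\catA^{\mathrm{op}}$.

Let $L\in\catA_\lambda$ be irreducible. Let $\beta_i(L)$ be the nilpotency
degree of the dot on $B_iL$. For $i\neq0$, define
\begin{equation}\label{sigma}
n_i(L):=\lambda_i-\varsigma_i,\qquad
\sigma_i(L):=\beta_i(L)-\beta_{j}(L)-n_i(L).
\end{equation}
According to \cite[Th.~5.4]{BSW}, $O_i(u)$ acts on $L$ as
$u^{\varsigma_i-\lambda_i}$, and
\begin{itemize}
\item $\beta_0(L)\equiv t(\lambda)\pmod2$;
\item $\sigma_i(L)=0$ if $a=0$;
\item $\{\sigma_h(L),\sigma_{-h}(L)\}=\{0,1\}$.
\end{itemize}
If $i\neq 0$ and $K$ is a composition factor of $B_jL$, then
$n_i(K)=n_i(L)+2-a$.

\begin{lem}\label{central}
The dot on $B_jL$ preserves every subobject, and it acts as zero on every
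irreducible subquotient.
\end{lem}

\begin{proof}
The bubble slide relation says that $O_j(u)$ acts on $B_jL$ as
$(u+y)^a(u-y)^{-2}$ times its value on $L$, where $y$ is the dot. So the
subleading coefficient of $O_j(u)$ acts on $B_jL$ as $(2+a)y$, and $2+a\neq0$
in $\kk$. This coefficient is a natural endomorphism of the identity functor
which vanishes on irreducible objects.
\end{proof}

For the rest of the section, suppose that $b:=\beta_j(L)>0$. Let $y$ be the dot
on $B_jL$, and let $N:=\ker y$. For $l\geq 0$, the map $y^l$ identifies
$\ker y^{l+1}/\ker y^l$ with $N\cap y^lB_jL$. Hence, $N$ and $B_jL$ have the
same composition factors, up to multiplicity.

\begin{lem}\label{key}
If $j\neq0$, the following holds on the subobject $B_iN$ of $B_iB_jL$:
\begin{equation}\label{keyeq}
t_{i,j}\,x^{\beta_i(L)-a}=\zeta_i(\lambda)(-y)^{b+\sigma_i(L)-1}\cu\ca.
\end{equation}
\end{lem}

\begin{proof}
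Let $X:=(u-x)^{-1}$ and $Y:=(u-y)^{-1}$. As $i\neq j$, the relation \eqref{r2}
gives $Ys=sX+Y\cu\ca X$ and $sY=Xs+X\cu\ca Y$. Therefore, on $B_iB_j$,
$$
sYs=s^2X+X\big(s\cu+\cu(\ca Y\cu)\big)\ca X.
$$
In terms involving $\cu\ca$, write $x'$ for the left dot applied before the
cap. By \eqref{r4}, the sum of these terms is
$$
\left(\frac{P_i(x)-P_i(x')}{(x-x')(u-x')}
+\frac{P_i(x)+\ca Y\cu}{(u-x)(u-x')}\right)\cu\ca.
$$
Using partial fractions and \eqref{r3}, we obtain
$$
sYs=-t_{i,j}(x-y)^{-a}X
+\zeta_i(\lambda)\left[\frac{O_i(u)}{(u-x)(u-x')}\right]_{u:<0}\cu\ca.
$$
Evaluate on $L$, multiply by $u^{\beta_i(L)}$, and take the
$u^{-1}$-coefficient. The left-hand side becomes $sy^{\beta_i(L)}s$. This is
zero, since here $y$ is the dot on $B_iL$. By \eqref{sigma}, we have
$u^{\beta_i(L)}O_i(u)=u^{m}$ for $m:=b+\sigma_i(L)$. Thus
$$
t_{i,j}(x-y)^{-a}x^{\beta_i(L)}
=\zeta_i(\lambda)\sum_{r+r'=m-1}x^r\,\cu\ca\,x^{r'}.
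$$
On $B_iN$, we have $y=0$ and $\ca x=-\ca y=0$. Finally, use $x\cu=-y\cu$.
\end{proof}

\begin{lem}\label{same}
On the subobject $B_jN$ of $B_jB_jL$, we have $x^{b-1}=0$ if $j\neq0$, and
$x^{b-1}=y^{b-1}\cu\ca$ if $j=0$.
\end{lem}

\begin{proof}
Let $D:=\sum_{r+r'=b-1}x^ry^{r'}$. Let
$C:=\sum_{r+r'=b-1}x^r\,\cu\ca\,y^{r'}$ if $j=0$, and $C:=0$ otherwise. Since
$y^b=0$, the relation \eqref{r2} gives $x^bs=D-C$. As $s^2=0$, it follows that
$Ds=Cs$. Now multiply \eqref{r2} on the left by $D$, which commutes with $y$.
This gives $D=0$ if $j\neq0$, and
\begin{equation}\label{Deq}
D=D\cu\ca+Csx-yCs\qquad\text{if }j=0.
\end{equation}
Since $D=x^{b-1}$ on $B_jN$, the first case is proved.

Suppose that $j=0$, and let $t:=t(\lambda)$. As $O_0(u)=u^{-1}$ on $L$, the
relation \eqref{r3} shows that $\ca y^l\cu=t\delta_{l,0}$. From \eqref{r2},
$$
\ca y^rs=\ca sx^r-\sum_{l+l'=r-1}\big(\ca y^l-(\ca y^l\cu)\ca\big)x^{l'}.
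$$
The curl relation says that $\ca s=0$ when $j=0$. So $\ca y^rs$ is zero for
$r=0$, it is $(t-1)\ca$ for $r=1$, and it is a scalar multiple of
$\ca y^{r-1}$ in general. Hence, on $B_0N$, we have $Csx=0$ and
$-yCs=(t-1)x^{b-1}\cu\ca$. (The last formula is also correct when $b=1$, since
then $t=1$.) Also $D\cu=t\,x^{b-1}\cu$, because $b\equiv t\pmod2$. So
\eqref{Deq} restricts to
$$
x^{b-1}=(2t-1)x^{b-1}\cu\ca=y^{b-1}\cu\ca.\qedhere
$$
\end{proof}

\begin{cor}\label{bounds}
If $j\neq0$, every composition factor $K$ of $B_jL$ satisfies
$\beta_j(K)\leq\beta_j(L)-1$. If also $\sigma_i(L)=1$, then
$\beta_i(K)\leq\beta_i(L)+1$.
\end{cor}

\begin{proof}
We may view $K$ as a subquotient of $N$. Apply Lemmas~\ref{same} and
\ref{key}, noting that the right-hand side of \eqref{keyeq} vanishes when
$\sigma_i(L)=1$.
\end{proof}

\section{Socles}\label{socles}

We continue with $j=-i$ and $a=a_{i,j}$. For irreducible $K$ and $L$, we write
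$L\arr jK$ if $K$ is a subobject {\em or} a quotient of $B_jL$. By adjunction,
this is equivalent to $K\arr iL$. Theorem~\ref{thma}(i) will show that this
agrees with the notation in the introduction.

\begin{defin}
We say that $B_jL$ is {\em tight} if $j=0$ or $\sigma_i(L)=0$.
\end{defin}

So $B_jL$ is always tight when $j\neq\pm h$, and exactly one of $B_hL$ and
$B_{-h}L$ is tight. For $a=0$, the next theorem recovers the result of Chuang
and Rouquier.

\begin{theo}\label{tight}
Suppose that $B_jL$ is tight and $b:=\beta_j(L)>0$. Let $K:=y^{b-1}B_jL$.
\begin{enumerate}
\item[(i)] The object $K$ is irreducible. It is the socle of $B_jL$, and it is
isomorphic to the head.
\item[(ii)] We have $\beta_i(K)=\beta_i(L)+1-a$ if $j\neq0$, and
$\beta_0(K)=\beta_0(L)$ if $j=0$. The image of $x^{\beta_i(K)-1}$ on $B_iK$ is
isomorphic to $L$.
\item[(iii)] We have $[B_jL:K]=b$, and every other composition factor $K'$ of
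$B_jL$ satisfies $\beta_i(K')<\beta_i(K)$.
\end{enumerate}
\end{theo}

\begin{proof}
Let $r:=\beta_i(L)-a$ if $j\neq0$, and $r:=b-1$ if $j=0$. By Lemmas~\ref{key}
and \ref{same}, there is $c\in\kk^\times$ such that
\begin{equation}\label{main}
x^r=c\,y^{b-1}\cu\ca\qquad\text{on }B_iN.
\end{equation}
Let $N'$ be a non-zero subobject of $N$. The map $\ca\colon B_iN'\to L$ is
adjoint to the inclusion of $N'$, so it is non-zero, hence surjective. As
$B_iN'$ is stable under $x$, the identity \eqref{main} shows that the image of
$y^{b-1}\cu\colon L\to B_iB_jL$ lies in $B_iN'$. By adjunction, the map
$y^{b-1}\colon B_jL\to B_jL/N'$ is zero. That is, $K\subseteq N'$.

By Lemma~\ref{central}, every non-zero subobject of $B_jL$ meets $N$, so it
contains $K$. Thus $K$ is irreducible and is the socle. The same argument in
$\catA^{\mathrm{op}}$ shows that the head is the coimage of $y^{b-1}$. This
proves (i).

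On $B_iK$, the identity \eqref{main} factors $x^r$ as a surjection onto $L$
followed by a non-zero map. Also $x^{r+1}=-cy^b\cu\ca=0$. This proves (ii).

By \eqref{main}, $x^r$ maps $B_iN$ into $B_iK$. So every composition factor
$K'$ of $N/K$ has $\beta_i(K')\leq r<\beta_i(K)$. Part (iii) follows, since
each of the $b$ layers $N\cap y^lB_jL$ lies between $K$ and $N$.
\end{proof}

The next lemma is where the factor 2 in \eqref{constants} comes into play.

\begin{lem}\label{two}
Suppose that $j=\pm h$, that $L\arr jK$, and that $\sigma_i(L)=0$. Then
$\sigma_i(K)=0$ and $\beta_j(K)=\beta_j(L)-1$.
\end{lem}

\begin{proof}
The second assertion follows from the first, using \eqref{sigma} and
Theorem~\ref{tight}(ii). Suppose that the first is false. Then $B_jL$ and
$B_iK$ are both tight. This situation is symmetric, so we may assume that
$i=h$. Let $\lambda$ be the iweight of $L$, and set $b:=\beta_j(L)$ and
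$b':=\beta_i(K)=\beta_i(L)+2$.

Factor $y^{b-1}=\iota\pi$, with $\pi\colon B_jL\to K$ and
$\iota\colon K\to B_jL$. Their mates are
$$
\pi^\sharp:=B_i\pi\circ\cu\colon L\to B_iK,\qquad
\iota^\flat:=\ca\circ B_i\iota\colon B_iK\to L.
$$
On $B_iK$, the identity \eqref{keyeq} reads
$x^{b'-1}=c\,\pi^\sharp\iota^\flat$, where $c=(-1)^{b-1}$ by
\eqref{constants}. This is a factorization of the same kind for $B_iK$, with
inclusion $\pi^\sharp$ and projection $c\iota^\flat$. So we can apply the same
identity with the roles of $(L,j)$ and $(K,i)$ interchanged. Using the zig-zag
identities, we get
$$
y^{b-1}=c'\,(c\iota^\flat)^\sharp(\pi^\sharp)^\flat=cc'\,\iota\pi=cc'\,y^{b-1},
$$
where $c'=(-1)^{b'-1}\zeta_{-h}(\lambda-\alpha_{-h})/t_{-h,h}$. Hence $cc'=1$.

On the other hand, $(\lambda-\alpha_{-h})_h=\lambda_h+3$, so
$c'=2(-1)^{b'+\lambda_h}$ by \eqref{constants}. The equation $\sigma_h(L)=0$
says that $b'-2-b=\lambda_h-1$. Therefore $c'=2(-1)^{b-1}$ and $cc'=2$, a
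contradiction.
\end{proof}

\section{Forks}\label{forks}

In this section $j=-i=\pm h$. Let $E$ and $F$ be the matrices of composition
multiplicities for $B_i$ and $B_j$. The Grothendieck ring of the 2-iquantum
group satisfies the iSerre relations \cite{BWW}. At $q=1$, these give
\begin{equation}\label{serre}
[E,[E,F]]=-4E,\qquad[F,[F,E]]=-4F.
\end{equation}
For $k\in\{i,j\}$, let $\ell_k(L):=\max\{m\geq0\mid B_k^mL\neq0\}$. By
Corollary~\ref{bounds}, we have $\ell_k(L)\leq\beta_k(L)$. Define
$$
\kappa_j(L):=\ell_i(L)-\ell_j(L)-n_i(L),
$$
and define $\kappa_i(L)$ symmetrically. As $n_i+n_j=-1$, we have
$\kappa_i+\kappa_j=1$.

\begin{lem}\label{strings}
Let $L$ be irreducible.
\begin{enumerate}
\item[(i)] Every composition factor $K$ of $B_jL$ satisfies
$\ell_j(K)\leq\ell_j(L)-1$ and $\ell_i(K)\leq\ell_i(L)+1$. If $L\arr jK$, then
both are equalities and $\kappa_j(K)=\kappa_j(L)-1$.
\item[(ii)] The object $B_jL$ is tight if and only if $\kappa_j(L)\leq0$.
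Moreover,
$$
\beta_j(L)=\ell_j(L)+\max(\kappa_j(L)-1,0).
$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) The first inequality is clear. By \eqref{serre},
$$
E^{m+1}F=\big(FE+(m+1)[E,F]-2m(m+1)\big)E^m.
$$
Taking $m=\ell_i(L)+1$ gives the second inequality. If $L\arr jK$, then $L$ is
a composition factor of $B_iK$, which gives the opposite inequalities. Finally,
$n_i(K)=n_i(L)+3$.

(ii) If $\sigma_i(L)=0$, then $\ell_j(L)=\beta_j(L)$, by Lemma~\ref{two} and
induction on $\beta_j(L)$. Hence $\kappa_j(L)=\ell_i(L)-\beta_i(L)\leq0$. If
$\sigma_i(L)=1$, then $\ell_i(L)=\beta_i(L)$ by symmetry. Hence
$\kappa_j(L)=1+\beta_j(L)-\ell_j(L)\geq1$.
\end{proof}

\begin{lem}\label{loose}
If $\kappa_j(L)\geq2$, then $B_jL$ has irreducible socle and head, both
isomorphic to $y^{\beta_j(L)-1}B_jL$.
\end{lem}

\begin{proof}
Suppose that $L\arr jK$. Then $\kappa_i(K)\leq0$, so $B_iK$ is tight, with
socle and head $L$. By adjunction, $\Hom(K,B_jL)$ and $\Hom(B_jL,K)$ are
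one-dimensional. Theorem~\ref{tight}(ii), applied to $K$, shows that
$K\cong y^{\beta_j(L)-1}B_jL$. So $K$ is unique.
\end{proof}

One case remains. Note that if $L\arr jK$ and $\kappa_j(L)=1$, then
$\kappa_i(K)=1$ too.

\begin{theo}\label{critical}
Suppose that $\kappa_j(L)=1$ and $B_jL\neq0$. Let $K$ be a composition factor
of $B_jL$ with $\ell_j(K)=\ell_j(L)-1$ and $\ell_i(K)=\ell_i(L)+1$. Then
$\Hom(K,B_jL)$ and $\Hom(B_jL,K)$ are one-dimensional, and
$[B_jL:K]\geq\beta_j(L)$. There are at most two such $K$. If there are two,
then $B_iK$ has socle $L$ for both of them.
\end{theo}

\begin{proof}
Let $\lambda$ be the iweight of $L$. Set $l:=\ell_i(L)$,
$b:=\ell_j(L)=\beta_j(L)$ and $d:=l+b$. For $0\leq m\leq d$, let $\Gamma_m$ be
the set of irreducible objects of iweight $\lambda-(m-l)\alpha_j$ with
$\ell_i=m$ and $\ell_j=d-m$. On $\Gamma_m$, we have $\kappa_j=1+l-m$, and
$\beta_i$ and $\beta_j$ are constant by Lemma~\ref{strings}(ii). Neither $B_i$
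nor $B_j$ increases $\ell_i+\ell_j$. So the restrictions of $E$ and $F$ to
$\bigcup_m\Gamma_m$ still satisfy \eqref{serre}. From now on, $E$ and $F$
denote these restrictions.

\medskip\noindent\underline{Claim 1}: {\em Between $\Gamma_l$ and
$\Gamma_{l+1}$, we have $FEF=2b(l+1)F$ and $EFE=2b(l+1)E$.}

\smallskip\noindent Proof:
By \eqref{serre}, $e:=E$ and $f:=F/2$ define an action of $\mathfrak{sl}_2$ on
$\bigoplus_m\Q\Gamma_m$. In the Karoubian case, we use the transposed matrices
instead. As $e$ and $f$ are nilpotent, this module is a direct sum of
finite-dimensional irreducible modules, which may be chosen to be graded by
$m$.

If $l<m<d$, Theorem~\ref{tight}(iii) shows that $F$ maps each element of
$\Gamma_m$ to a non-zero multiple of an element of $\Gamma_{m+1}$. By
Lemma~\ref{loose}, with $i$ and $j$ interchanged, the resulting function
$\Gamma_m\to\Gamma_{m+1}$ is a bijection. Symmetrically, $E$ is an invertible
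monomial matrix from $\Gamma_m$ to $\Gamma_{m-1}$ for $0<m\leq l$.
Consequently, an irreducible summand which meets both of the degrees $l$ and
$l+1$ meets all of the degrees $0,\dots,d$. On such a summand, $ef$ acts in
degree $l$, and $fe$ acts in degree $l+1$, as the scalar $(l+1)(d-l)$. On all
other summands, both maps between these two degrees vanish. The claim follows.

\medskip\noindent\underline{Claim 2}: {\em Between $\Gamma_l$ and
$\Gamma_{l+1}$, we have $F=bF'$ and $E=(l+1)E'$, where $F'$ and $E'$ record
the multiplicities in the kernels of the dots.}

\smallskip\noindent Proof:
Take $M\in\Gamma_l$. The nil-Hecke algebra of rank $b$ acts on $B_j^bM$, and
the rightmost dot satisfies $y^b=0$. The corresponding cyclotomic quotient is a
matrix algebra. Its irreducible module is the coinvariant algebra, which is
free over $\kk[y]/(y^b)$. So $\ker y=\operatorname{im}y^{b-1}$ on $B_j^bM$.
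By exactness, $B_j^{b-1}$ kills the quotient $\ker y/y^{b-1}B_jM$. So this
quotient has no composition factor in $\Gamma_{l+1}$, and each element of
$\Gamma_{l+1}$ has the same multiplicity in all $b$ layers of $B_jM$. This
proves the claim for $F$. The proof for $E$ is symmetric.

\medskip
We now have matrices with non-negative integer entries such that
\begin{equation}\label{FEF}
F'E'F'=2F',\qquad E'F'E'=2E'.
\end{equation}
In the rest of the proof, $L,L'$ are arbitrary elements of $\Gamma_l$, and
$K,K'$ are arbitrary elements of $\Gamma_{l+1}$. The kernel and the cokernel of
a dot have the same composition multiplicities. So Lemma~\ref{central} and
adjunction give
\begin{equation}\label{hombound}
\dim\Hom(K,B_jL),\ \dim\Hom(B_jL,K)\ \leq\ \min(F'_{K,L},E'_{L,K}).
\end{equation}
Call $L$ and $K$ {\em partners} if $w(L,K):=E'_{L,K}F'_{K,L}$ is positive. If
$L\arr jK$, then they are partners by \eqref{hombound}. In particular, every
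element of $\Gamma_l\cup\Gamma_{l+1}$ has a partner. Let
$p_L:=\sum_{K'}w(L,K')$ and $q_K:=\sum_{L'}w(L',K)$.

Fix $L$ and $K$ with $F'_{K,L}>0$, and let $w:=w(L,K)$. By \eqref{FEF},
\begin{equation}\label{count}
2F'_{K,L}=(p_L+q_K-w)F'_{K,L}
+\sum_{L'\neq L,\ K'\neq K}F'_{K,L'}E'_{L',K'}F'_{K',L}.
\end{equation}
Suppose that $w=0$. Choose a partner $K'\neq K$ of $L$ and a partner
$L'\neq L$ of $K$. Then $2E'_{L',K'}\geq E'_{L',K}F'_{K,L}E'_{L,K'}>0$. So the
last sum in \eqref{count} is positive, which is impossible as $p_L+q_K\geq2$.

Thus $1\leq w\leq p_L,q_K$, and $p_L+q_K-w\leq2$. It follows that
$p_L,q_K\leq2$, and that $p_L=w$ or $q_K=w$. If $p_L=w$, then $K$ is the only
partner of $L$, so it occurs in both the socle and the head of $B_jL$. If
$q_K=w$, then $L$ occurs in both the socle and the head of $B_iK$. Either way,
the two spaces in \eqref{hombound} are non-zero. They are one-dimensional since
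$w\leq2$. Also $[B_jL:K]\geq b$ by Claim 2. Finally, $L$ has at most two
partners. If it has two, then $w=1$ and $p_L=2$, so $q_K=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thma}]
Parts (i) and (ii) follow from Theorem~\ref{tight}, Lemma~\ref{loose} and
Theorem~\ref{critical}. For (iii), the function $\kappa_h$ drops by one along
each arrow labelled $h$, and directed paths are finite. A vertex can have two
outgoing arrows only if $\kappa_h=1$, and two incoming arrows only if
$\kappa_h=0$. By Theorem~\ref{critical}, the arrows between these two levels
form components with one or two arrows. In each such component, $\ell_h$ and
$\ell_{-h}$ are constant on each level. This gives the shapes in (iii).

For the last assertion, note that $(\alpha_i)_k=a_{k,i}-a_{-k,i}$ is at least
$2$ if and only if $k=i\neq0$. So the objects $B_iL$ for different $i$ have
different iweights.
\end{proof}

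These results also show that
\begin{equation}\label{mult}
[B_jL:K]\geq\beta_j(L)\qquad\text{whenever }L\arr jK,
\end{equation}
for every $j\in I$, with equality if $B_jL$ is tight. In the setting of
Lemma~\ref{loose}, this holds because $K$ lies in every layer of $B_jL$.

\section{Kac--Moody to iquantum}\label{compare}

Suppose now that the irreducible objects are labelled as $L(b)$ by a set
$\mathcal B$. Suppose also that $\mathcal B$ has partially defined injective
operators $\te_i$ $(i\in I)$, and that the number $\eps_i(b)$ of times that
$\te_i$ can be applied to $b$ is finite. We abbreviate $L(b)$ to $b$ in the
notation for arrows and $\beta$-numbers. We assume:
\begin{enumerate}
\item[(B1)] if $b\arr ib'$ and $b'\neq b$, then $b'=\te_ib$ or $b=\te_{-i}b'$;
\item[(B2)] if $\eps_i(b)>0$, then $[B_iL(b):L(\te_ib)]=\eps_i(b)$.
\end{enumerate}
An arrow from $b$ to itself is called a {\em loop}. For iweight reasons, it is
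necessarily labelled by $0$. The following theorem determines all other arrows.

\begin{theo}\label{comparison}
Let $L(b)$ have iweight $\lambda$, and let $i\in I$. If $i=0$, assume that there
is no loop at $b$.
\begin{enumerate}
\item[(i)] If $i\neq0$, then
$\beta_i(b)=\max\big(\eps_i(b),\ \eps_{-i}(b)+\lambda_i-\varsigma_i\big)$.
\item[(ii)] If $i=0$, then $\beta_0(b)$ is whichever of $\eps_0(b)$ and
$\eps_0(b)+1$ is congruent to $t(\lambda)$ modulo $2$. In the second case, $b$
is in the image of $\te_0$.
\item[(iii)] If $\eps_i(b)>0$, there is an arrow $b\arr i\te_ib$ if and only if
$\beta_i(b)=\eps_i(b)$.
\end{enumerate}
\end{theo}

\begin{proof}
Call an arrow {\em leading} if it has the form $b\arr k\te_kb$. By (B1), an
arrow which is not a loop is leading or is the reverse of a leading arrow. For
$k\neq0$, (B2) and Corollary~\ref{bounds} show that $B_k^{\eps_k(b)}L(b)\neq0$
and $\beta_k(b)\geq\eps_k(b)$. So (B2) and \eqref{mult} imply, for every $k$,
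that
\begin{equation}\label{lead}
b\arr k\te_kb\quad\Longrightarrow\quad\beta_k(b)=\eps_k(b).
\end{equation}
Let $j:=-i$ and $a:=a_{i,j}$. We consider three cases.

\smallskip\noindent\underline{Case $a=2$}.
If $B_0L(b)=0$, then $\beta_0(b)=\eps_0(b)=0$. Otherwise there is a unique arrow
$b\arr0b'$. If it is leading, then $\beta_0(b)=\eps_0(b)$. If not, then
$b=\te_0b'$, and
$\beta_0(b)=\beta_0(b')=\eps_0(b')=\eps_0(b)+1$. This proves (ii) and (iii).

\smallskip
In the other two cases, suppose that $B_jL(b)$ is tight and that its arrow
$b\arr jb'$ is not leading. Then $b=\te_ib'$. By Theorem~\ref{tight}(ii) and
\eqref{lead},
\begin{equation}\label{notlead}
\beta_i(b)+1-a=\beta_i(b')=\eps_i(b')=\eps_i(b)+1.
\end{equation}
As the statement is symmetric in $i$ and $j$, it is enough to prove (iii) for
$j$.

\smallskip\noindent\underline{Case $a=0$}.
By \eqref{lead} and \eqref{notlead}, either $\beta_j(b)=\eps_j(b)$ or
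$\beta_i(b)=\eps_i(b)$. Since $\beta_i(b)=\beta_j(b)+\lambda_i$, this proves
(i). For (iii), suppose that $\beta_j(b)=\eps_j(b)>0$. The composition factor
$K:=L(\te_jb)$ of $B_jL(b)$ has $\beta_j(K)\geq\beta_j(b)-1$, hence
$\beta_i(K)\geq\beta_i(b)+1$. So it is the socle, by Theorem~\ref{tight}(iii).

\smallskip\noindent\underline{Case $a=-1$}.
Now \eqref{notlead} contradicts $\beta_i(b)\geq\eps_i(b)$. Thus, {\em the arrow
defined by a non-zero tight object is always leading}. If $\sigma_i(b)=0$, it
follows that $\beta_j(b)=\eps_j(b)$, so
$\beta_i(b)=\eps_j(b)+n_i(b)\geq\eps_i(b)$. If $\sigma_i(b)=1$, then
$\beta_i(b)=\eps_i(b)$ by symmetry, and
$\eps_j(b)+n_i(b)\leq\beta_j(b)+n_i(b)<\beta_i(b)$. This proves (i).

For (iii), suppose that $m:=\beta_j(b)=\eps_j(b)>0$. We may assume that
$B_jL(b)$ is not tight. As $\eps_j\leq\ell_j\leq\beta_j$, Lemma~\ref{strings}
gives $\kappa_j(b)=1$. It also gives $\beta_i(b)=\ell_i(b)=:l$. Let
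$K:=L(\te_jb)$. By Corollary~\ref{bounds},
$$
\ell_j(K)=\beta_j(K)=m-1,\qquad\beta_i(K)\leq l+1.
$$
Since $n_i(K)=n_i(b)+3=l-m+2$, we have $\sigma_i(K)=\beta_i(K)-l-1$. As this is
non-negative, $\beta_i(K)=l+1$ and $\sigma_i(K)=0$. In particular,
$\kappa_j(K)\leq0$, and there is some arrow $b''\arr jK$.

If $\kappa_j(K)<0$, then $B_jL(b'')$ is tight, so this arrow is leading. Then
$b''=b$ by the injectivity of $\te_j$, which is a contradiction. Therefore
$\kappa_j(K)=0$, and $\ell_i(K)=\beta_i(K)=l+1$. Now Theorem~\ref{critical}
gives the arrow $b\arr jK$.
\end{proof}

\section{Classical groups}\label{groups}

We prove Theorem~\ref{thmb}, using the notation from the introduction. Let
$\mathfrak g$ be the Lie algebra of $G$, and let $\Omega$ be the Casimir tensor
for half of the trace form on $V$. The category of finite-dimensional rational
$G$-modules is a Brauer categorification, with $B=V\otimes-$ and dot
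$\eta(\Omega+\frac{N-\eta}2)$; see \cite{RS} and \cite[Ex.~4.13]{BSW}.

Grade all modules by the degree $|\mu|:=\mu_1+\cdots+\mu_n$ of their weights.
The Levi subgroup of degree zero is $\operatorname{GL}_n$ or its double cover.
We have $V=W\oplus W^*$ or $V=W\oplus\kk v_0\oplus W^*$, where $W$ is the
natural $\operatorname{GL}_n$-module, in degree one. The top degree of $L(\mu)$
is $|\mu|$, and the component in that degree is the irreducible module
$L^0(\mu)$ for the Levi subgroup \cite[II.2.11]{J}.

On the top component $W\otimes L^0(\mu)$ of $V\otimes L(\mu)$, the operator
$\Omega$ acts as $\sum_{r,r'}E_{r,r'}\otimes E_{r',r}$. So the top component of
$B_iL(\mu)$ is the translation of $L^0(\mu)$ which adds a node in a row $r$
with $c_r+\eta=i$. By \cite[Ths.~A--B]{BK}, this translation is zero if
$\eps_i(\mu)=0$. Otherwise, its socle and head are both $L^0(\te_i\mu)$, and
this composition factor has multiplicity $\eps_i(\mu)$. Similarly, the summand
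of $W^*\otimes L^0(\mu)$ which removes a node in a row with $c_r=i$ is non-zero
if and only if $\varphi_i(\mu)>0$. For half-integral $\mu$, one first twists by
a square root of the determinant.

\begin{lem}\label{groupaxioms}
The operators $\te_i$ preserve dominance, and they satisfy {\rm(B1)} and
{\rm(B2)}. Loops can occur only when $N$ is odd.
\end{lem}

\begin{proof}
Taking the component of degree $|\mu|+1$ is exact, and no composition factor of
$V\otimes L(\mu)$ has a larger degree. This gives the first assertion and (B2).
Suppose that $L(\nu)\subseteq B_iL(\mu)$. The weight of a highest weight vector
in $V\otimes L(\mu)$ differs from $\mu$ by a weight of $V$. So either
$|\nu|=|\mu|\pm1$, or $\nu=\mu$ and $N$ is odd. If $|\nu|=|\mu|+1$, we pass to
top components to see that $\nu=\te_i\mu$. If $|\nu|=|\mu|-1$, we do the same
for the adjoint surjection $B_{-i}L(\nu)\to L(\mu)$.
\end{proof}

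\begin{lem}\label{groupweights}
The iweight $\lambda$ of $L(\mu)$ satisfies
$t(\lambda)\equiv\eps_0(\mu)+\varphi_0(\mu)+N\pmod2$ and, for $i\neq0$,
$$
\lambda_i-\varsigma_i=\big(\eps_i(\mu)-\varphi_i(\mu)\big)
-\big(\eps_{-i}(\mu)-\varphi_{-i}(\mu)\big)-\delta_{i,(-1)^Nh}.
$$
\end{lem}

\begin{proof}
Let $f(u):=u^{N-2n}\prod_r(u-c_r-\eta)(u+c_r)$. Over the complex numbers, this
is the minimal polynomial of the dot on $V\otimes M$, for a Verma module $M$ of
generic highest weight $\mu$. By \cite[Cor.~4.5]{BSW}, the Brauer bubble
generating function acts on $M$ as
$$
\frac{u-(-1)^Nh}u\cdot\frac{(-1)^Nf(-u)}{f(u)}.
$$
The coefficients of this generating function are central elements of
$U(\mathfrak g)$ defined over $\Z[\frac12]$. They act on a highest weight
vector by polynomials in $\mu$ over $\Z[\frac12]$. So the same formula holds
for $L(\mu)$ over $\kk$.

By \cite[Lem.~4.6(iii)]{BSW}, $\lambda$ is the image of
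$\sum_im_i\varpi_i+(N-2n)\varpi_h$, where $m_i$ is the multiplicity of $i$ as a
root of $f$. The number $m_i-\delta_{i,0}(N-2n)$ counts the signs $+$ in the
$i$-signature together with the signs $-$ in the $(-i)$-signature. Signs are
deleted in pairs, so the lemma follows.
\end{proof}

\begin{lem}\label{loops}
If $N$ is odd, there is a loop at $\mu$ if and only if $\varphi_0(\mu)=0$.
\end{lem}

\begin{proof}
Suppose that there is no loop and that $\varphi_0(\mu)=0$. By
Lemma~\ref{groupweights} and Theorem~\ref{comparison}(ii), $\mu$ is in the image
of $\te_0$. This contradicts $\varphi_0(\mu)=0$.

Conversely, suppose that $L(\mu)$ embeds in $V\otimes L(\mu)$. Let $L^{-1}$ be
the component of $L(\mu)$ of degree $|\mu|-1$. On $L^0(\mu)$, the embedding has
the form
$$
\xi\mapsto c\,v_0\otimes\xi+\sum_rw_r\otimes\xi_r,
$$
where $c\in\kk$, the $w_r$ are the standard basis of $W$, and
$\xi_r\in L^{-1}$. Choose the basis $e_r$ of $\mathfrak g_1$ so that
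$e_rv_0=w_r$. The image of $\xi$ is killed by each $e_{r'}$, so
$e_{r'}\xi_r=-c\,\delta_{r,r'}\xi$. No non-zero vector of $L^{-1}$ is killed by
$\mathfrak g_1$, so $c\neq0$. It follows that the action map
$L^{-1}\to\Hom(\mathfrak g_1,L^0(\mu))$ is surjective.

As $L^{-1}=\mathfrak g_{-1}L^0(\mu)$, the composite
$\mathfrak g_{-1}\otimes L^0(\mu)\to\Hom(\mathfrak g_1,L^0(\mu))$ is surjective
too. Both spaces are isomorphic to $W^*\otimes L^0(\mu)$. For a suitable basis
$f_r$ of $\mathfrak g_{-1}$, we have $[e_{r'},f_r]=E_{r',r}$. So the composite
is a non-zero multiple of the operator $-\sum E_{r,r'}\otimes E_{r',r}$. On the
summand which removes a node in row $r$, this operator has the eigenvalue
$\mu_r+n-r=c_r$. Since it is invertible, $\varphi_0(\mu)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmb}]
The first assertion is Theorem~\ref{thma}. By (B1) and Lemma~\ref{loops}, it
remains to decide when there is an arrow $\mu\arr i\te_i\mu$. For $i\neq0$,
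Theorem~\ref{comparison} and Lemma~\ref{groupweights} give
$$
\beta_i(\mu)=\eps_i(\mu)
+\max\big(0,\ \varphi_{-i}(\mu)-\varphi_i(\mu)-\delta_{i,(-1)^Nh}\big).
$$
So the arrow exists if and only if $\mu$ is $i$-admissible. For $i=0$, and in
the absence of a loop, it exists if and only if $\eps_0(\mu)>0$ and
$\eps_0(\mu)\equiv t(\lambda)\pmod 2$. This is again admissibility. If there is
a loop, then it is the only arrow labelled $0$ at $\mu$, and $\mu$ is not
$0$-admissible.
\end{proof}

\begin{eg}
Let $G=\operatorname{Sp}_6$, $p=3$ and $\mu=(1,0,0)$, so that $L(\mu)=V$. Then
$(c_1,c_2,c_3)=(-h,0,-h)$. We have $\te_h\mu=(1,1,0)$, $\varphi_h(\mu)=0$ and
$\varphi_{-h}(\mu)=2$. So $\mu$ is not $h$-admissible, and $L(1,1,0)$ is not in
the socle of $V\otimes V$. Indeed, $\bigwedge^2V$ has trivial socle in this
characteristic.
\end{eg}

\section{Cyclotomic quotients}\label{cyclotomic}

Let $f(u)\in\kk[u]$ be monic of positive degree, and let $\cB(f)$ be the
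cyclotomic Brauer category of \cite[Def.~10.1]{BSW}. It is a Karoubian Brauer
categorification. The algebra $A_m:=\End_{\cB(f)}(B^{\otimes m})$ is the
cyclotomic Brauer, or Nazarov--Wenzl, algebra. For $f(u)=u-c$, the defining
bubble relation gives the circle the value $2c+1$. So we obtain the Brauer
algebra with parameter $\delta$ by taking $c=\frac{\delta-1}2$.

For a $\cB(f)$-module $M$, let $M(m):=M(B^{\otimes m})$. Then
$(BM)(m)=M(m+1)$. Here the dot acts as {\em minus} the dot on the leftmost of
the $m+1$ strings, because of the dot slide relation.

The quotient of $A_m$ by the morphisms which factor through fewer strings is
the degenerate cyclotomic Hecke algebra $H_m^f$ \cite{AMR,RS}. So the
irreducible $\cB(f)$-modules $L(b)$ are labelled by the irreducible modules
$D(b)$ of all of the algebras $H^f_m$; see \cite{GRS1}. Writing $|b|$ for the
rank, we have $L(b)(|b|)=D(b)$, and $L(b)(m)=0$ unless
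$m-|b|\in2\Z_{\geq0}$. The non-zero modules $D_m(b):=L(b)(m)$ are the
irreducible $A_m$-modules.

We recall the branching theory of $H_m^f$ from \cite{GV} and
\cite[Chs.~5, 9--10]{K2}. The generalized $i$-eigenspace of the last dot on the
restriction of $D(b)$ is zero, or it has irreducible socle and head
$D(\te_ib)$. This composition factor has multiplicity $\eps_i(b)$. The
operators $\te_i$ make the labelling set into the highest weight crystal of
highest weight $\Lambda:=\sum_im_i\varpi_i$, where $m_i$ is the multiplicity of
$i$ as a root of $f$. As usual, $\varphi_i(b)=\eps_i(b)+h_i(\wt b)$. For
$\deg f=1$, these are the notions used in Theorem~\ref{thmc}.

\begin{theo}\label{cyc}
Join $b$ and $\te_ib$ by an edge if
$$
\begin{cases}
\varphi_{-i}(b)\leq\varphi_i(b)+\delta_{i,(-1)^{\deg f+1}h}&\text{for }i\neq0,\\
\varphi_0(b)\text{ is even}&\text{for }i=0.
\end{cases}
$$
Then the socle and the head of $BL(b)$ are both $\bigoplus_{b'}L(b')$, summing
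over the neighbors $b'$ of $b$. If $|b|<m$ and $|b|\equiv m\pmod2$, the socle
of the restriction of $D_m(b)$ to $A_{m-1}$ is $\bigoplus_{b'}D_{m-1}(b')$.
\end{theo}

\begin{proof}
We apply Theorem~\ref{comparison} with $\te_{-i}$ in the role of $\te_i$. The
module $B_{-i}L(b)$ vanishes below rank $|b|-1$. In that rank, it is the
generalized $i$-eigenspace of the restriction of $D(b)$. This gives (B2). If
there is an arrow between $b$ and $b'$, then $|b'|\geq|b|-1$ and
$|b|\geq|b'|-1$. So $|b'|=|b|\pm1$ by parity, and there are no loops.
Evaluating in the smaller of the two ranks gives (B1).

By \cite[Lem.~4.6]{BSW}, the irreducible module of rank zero has iweight
$\Lambda$ if $\deg f$ is even, and $\Lambda+\varpi_h$ if $\deg f$ is odd. By
(B2) and induction on $|b|$, the iweight $\lambda$ of $L(b)$ is the image of
$\wt b$ or of $\wt b+\varpi_h$, respectively. Thus
$t(\lambda)\equiv\varphi_0(b)-\eps_0(b)\pmod2$ and, for $i\neq0$,
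$$
\eps_{-i}(b)+\lambda_{-i}-\varsigma_{-i}
=\eps_i(b)+\varphi_{-i}(b)-\varphi_i(b)-\delta_{i,(-1)^{\deg f+1}h}.
$$
The first assertion now follows from Theorems~\ref{thma} and \ref{comparison}.

For the second, let $b'$ be a neighbor of $b$. For all $k\geq0$, the space
$L(b')(k+1)$ contains a copy of $L(b)(k)$, and $L(b)(k+1)$ contains a copy of
$L(b')(k)$. Starting from the smaller of $|b|$ and $|b'|$, we deduce that
$D_{m-1}(b')\neq0$, as $|b'|\leq m-1$. So $\bigoplus_{b'}D_{m-1}(b')$ lies in
the socle of $(BL(b))(m-1)$, which is the restriction of $D_m(b)$.

Conversely, let $S$ be an irreducible $A_{m-1}$-submodule of this restriction.
The submodule of $BL(b)$ which it generates has value $S$ in rank $m-1$, and it
contains one of the summands $L(b')$ of the socle. Hence $S=D_{m-1}(b')$.
\end{proof}

\begin{eg}\label{forkeg}
Take the Brauer category with $\delta=2$ in characteristic zero. The partition
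$(1)$ has a good node of residue $h$, with $\varphi_{-h}=1$ and $\varphi_h=0$.
The partition $(1,1)$ has a good node of residue $-h$, with $\varphi_h=0$. So
both of these nodes define edges, and the socle of $B_{-h}L((1))$ is
$L(\varnothing)\oplus L((1,1))$. This is a fork.
\end{eg}

\end{document}
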